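# Sharp uniform-in-time propagation of chaos without a weak-interaction assumption

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $N$ diffusions in mean-field interaction, the relative entropy between the law of $k$ particles and its product limit is $O(k^2/N^2)$ on bounded time intervals. The known general uniform-in-time versions of this optimal bound require a weak interaction. We prove the uniform bound for regular interactions of any strength, whenever the limit equation is exponentially stable in $W_2$. The noise may be degenerate, and the interaction need not be pairwise. This settles two problems posed by Arnese and Lacker: removing the smallness condition, and treating flat-convex mean-field Langevin dynamics. It also covers kinetic Langevin dynamics at every friction.

## 1. Introduction

### 1.1 Setting

Let $A\in\mathbb R^{n\times n}$ and $J\in\mathbb R^{n\times d}$ satisfy the Kalman condition $\operatorname{rank}[J,AJ,\dots,A^{n-1}J]=n$. Write $m_z=\frac1N\sum_i\delta_{z^i}$, and consider

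$$dZ^i_t=AZ^i_t\,dt+J\big(K(Z^i_t,m_{Z_t})\,dt+dB^i_t\big),\qquad Z^i_0\ \text{i.i.d. with law }\mu_0. \tag{1.1}$$

Let $\rho^k_t$ be the law of $(Z^1_t,\dots,Z^k_t)$. The McKean–Vlasov equation is obtained by replacing $m_{Z_t}$ with the law of the solution. Let $S_t\nu$ be its law at time $t$ when the initial law is $\nu$, and put $\mu_t=S_t\mu_0$.

We write $H$, $\chi^2$ and $I$ for relative entropy, chi-square divergence and relative Fisher information. For a signed measure $\eta$ of mass zero, put $\|\eta\|=\sup\{\eta(f):\operatorname{Lip}f\le1\}$, so that $\|\nu-\nu'\|=W_1(\nu,\nu')$. We use two assumptions.

**(R) Regularity.** The force $K:\mathbb R^n\times\mathcal P_2(\mathbb R^n)\to\mathbb R^d$ is $L$-Lipschitz in $z$. It has flat (linear functional) derivatives $\delta^jK$ in $m$ for $j=1,2,3$. The forms $D^jK(z,m)[\eta_1,\dots,\eta_j]=\int\delta^jK\,d\eta_1\cdots d\eta_j$ satisfy
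$$|D^jK(z,m)[\eta_1,\dots,\eta_j]|\le L\|\eta_1\|\cdots\|\eta_j\|.$$

These bounds hold if the first three Wasserstein derivatives are bounded. For a pair interaction $K(z,m)=\int\phi(z,y)\,m(dy)$, (R) only asks that $\phi$ be Lipschitz.

**(S) Stability.** There are $\pi\in\mathcal P_2$ and $C_0,\lambda>0$ such that
$$W_2(S_t\nu,\pi)\le C_0e^{-\lambda t}W_2(\nu,\pi)\qquad\text{for all }\nu\in\mathcal P_2,\ t\ge0.$$

### 1.2 Previous results

Lacker [L] proved $H(\rho^k_t|\mu_t^{\otimes k})=O(k^2/N^2)$ on bounded time intervals and showed that this rate is optimal. Lacker and Le Flem [LL] made it uniform in time for interactions that are small relative to a log-Sobolev constant; see also [MRW]. Ren and Wang [RW] removed smallness at equilibrium.

Arnese and Lacker [AL] treat non-pairwise drifts $b(x,m)$ with six bounded derivatives and nondegenerate noise. Their uniform bound assumes the monotonicity condition

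$$\mathbb E\big[(b(X,\operatorname{Law}X)-b(Y,\operatorname{Law}Y))\cdot(X-Y)\big]\le-\lambda\,\mathbb E|X-Y|^2 \tag{1.2}$$

and the smallness condition $\|\nabla_Wb\|_\infty^2<\lambda^2/3$ on the Wasserstein derivative. They pose two problems:

1. Remove the smallness condition. They note that this is open even for pair interactions.
2. Treat mean-field Langevin dynamics with a flat-convex energy.

For flat-convex energies, the uniform entropy estimates of [CRW] (overdamped) and [CLRW] (kinetic) give order $k/N$ at best. Uniform estimates of optimal order against smooth test functions appear in [DT, BD]. In $\chi^2$, the order $N^{-2}$ is known for bounded pair interactions on bounded time intervals [HR]. In Rényi divergence, $\tilde O(k^3/N^2)$ is known at equilibrium for very weak interactions [Z].

### 1.3 New results

**Theorem 1.** Assume (R), (S), and $\int e^{a|z|^2}d\mu_0<\infty$ for some $a>0$. There are $C,c>0$, independent of $N$ and $k$, such that
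$$\sup_{t\ge0}H(\rho^k_t|\mu_t^{\otimes k})\le C\frac{k^2}{N^2}\quad(1\le k\le N),\qquad \sup_{t\ge0}\chi^2(\rho^k_t|\mu_t^{\otimes k})\le C\frac{k^2}{N^2}\quad(1\le k\le cN).$$

Condition (1.2) makes $S_t$ a strict $W_2$-contraction, so it implies (S). The regularity and initial conditions of [AL] imply ours. Theorem 1 therefore solves the first problem.

For the second, let $F:\mathcal P_2(\mathbb R^d)\to\mathbb R$ have flat derivative $U_m(x)$, and assume that $(x,m)\mapsto\nabla U_m(x)$ satisfies (R). The overdamped and kinetic mean-field Langevin dynamics are

$$dX=-\nabla U_m(X)\,dt+\sqrt2\,dB, \tag{1.3}$$
$$dX=V\,dt,\qquad dV=-\nabla U_m(X)\,dt-\gamma V\,dt+\sqrt{2\gamma}\,dB. \tag{1.4}$$

Here $m$ is the law, or the empirical measure, of the positions. Both systems have the form (1.1). Put
$$\mathcal F(\nu)=F(\nu)+\int\nu\log\nu,\qquad \mathcal I(\nu)=\int|\nabla\log\nu+\nabla U_\nu|^2d\nu .$$

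**(PL) Polyak–Łojasiewicz condition.** There is $\pi\in\mathcal P_2$ with $\pi\propto e^{-U_\pi}$ such that, for all $\nu\in\mathcal P_2$,
$$C^{-1}W_2^2(\nu,\pi)\le\mathcal F(\nu)-\mathcal F(\pi)\le C\,\mathcal I(\nu).$$

**Theorem 2.** Under (R) and (PL), the conclusions of Theorem 1 hold for (1.3), and for (1.4) with any $\gamma>0$, for every subgaussian initial law.

Condition (PL) holds in both standard convex regimes.

* **Flat convexity.** As in [CRW, CLRW], suppose that $F$ is convex, that $\mathcal F$ has a minimiser $\pi\propto e^{-U_\pi}$, and that the measures $\hat m\propto e^{-U_m}$ satisfy a uniform log-Sobolev inequality (LSI). Convexity gives $H(\nu|\pi)\le\mathcal F(\nu)-\mathcal F(\pi)\le H(\nu|\hat\nu)$. The LSI and Talagrand's inequality then give (PL). This solves the second problem.
* **Strong displacement convexity of $F$.** Here (PL) is classical [AGS].

The proof has a by-product.

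**Theorem 3.** Under (R) and (PL), the Gibbs measures $\pi_N\propto e^{-NF(m_x)}dx$ satisfy an LSI with a constant independent of $N$.

This is the qualitative part of a conjecture of Delgadino, Gvalani, Pavliotis and Smith [DGPS], for regular energies with a unique minimiser. See [M] for recent results on that conjecture for a class of models. We do not address the conjectured equality of constants.

**Sharpness and scope.** Take $dX^i=(-X^i+\frac\beta N\sum_jX^j)\,dt+\sqrt2\,dB^i$, with $\frac12<\beta<1$ and $\mu_0=\mathcal N(0,1)$. As $t\to\infty$, the entropy tends to $\frac12(u-\log(1+u))$, where $u=\frac{\beta}{1-\beta}\frac kN$. The $\chi^2$ divergence eventually becomes infinite if $u>1$. So the rate is optimal, and a restriction $k\le cN$ is necessary for $\chi^2$. Our constants are not explicit and may depend on the dimension. Singular forces are not covered.

### 1.4 Method

Our particle recursion resembles the scheme that He, Tan and Wu [HTW] use for discretised kinetic simulated annealing. They measure the law by an entropy relative to a moving reference, and contract it by hypocoercivity with frozen coefficients. The freezing error enters the marginal equation as a conditional expectation and becomes the source term of a one-step recursion.

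We freeze the measure argument instead of time, and our moving reference is $\mu_t^{\otimes N}$. The distorted-entropy computation of [HTW], which goes back to Villani [V], supplies the kinetic contraction in §7. In the particle recursion we use an integrated form of contraction (Lemma 6), which tolerates rough source terms.

The new difficulty is that the source term is comparable to the entropy itself, with a large constant. We show that after a long delay this constant becomes arbitrarily small (Lemma 8). This bounds the density of $cN$ particles in $L^3$. An orthogonal decomposition then gives the factor $k^2/N^2$ without iterating the BBGKY hierarchy.

## 2. Tools

Constants $C,c>0$ never depend on $N$, $k$ or $t$. Dependence on a horizon $T$ or a tolerance $\varepsilon$ is shown by a subscript. We write $\|\cdot\|_{\psi_2}$ for the subgaussian norm.

We use the following standard facts.

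* The entropy inequality $Q(\phi)\le H(Q|P)+\log P(e^\phi)$.
* An LSI tensorises, and it implies Poincaré's inequality and Talagrand's inequality $W_2^2\le CH$ [BGL, G].
* For a Brownian motion $W$ and an adapted process $w$, the law of $W+\int w$ has entropy at most $\frac12\mathbb E\int|w|^2$ relative to Wiener measure [Le].

Given a flow of measures $(\nu_s)$, the *frozen equation* is
$$dZ=AZ\,ds+J\big(K(Z,\nu_s)\,ds+dB\big).$$
On an interval of length $T$, its solution is a $C_T$-Lipschitz function of the starting point and of the noise path, whatever the flow. Hence, for a deterministic starting point, $\|Z_s-\mathbb EZ_s\|_{\psi_2}\le C_T$. By Gross's inequality, the law of $Z_s$ also satisfies an LSI with constant $C_T$. Synchronous coupling gives

$$W_p(S_t\nu,S_t\nu')\le e^{Ct}W_p(\nu,\nu'),\qquad p=1,2. \tag{2.1}$$

Let $P_{s,t}$ be the transition kernels of the equation frozen along $(\mu_t)$. Thus $\mu_sP_{s,t}=\mu_t$.

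**Harnack inequalities.** We use coupling by change of measure, as in [W]. By the Kalman condition, there is a solution of $\dot\xi=A\xi+Ju$ with $\xi_0=z'-z$, $\xi_1=0$ and $|u|+|\xi|\le C|z-z'|$. Let $Z$ start from $z$ and be frozen along $(\nu_s)$. Then $Z+\xi$ starts from $z'$, equals $Z$ at time $1$, and solves the equation frozen along $(\nu'_s)$ with noise $B+\int w$, where
$$|w_s|\le C|z-z'|+LW_1(\nu_s,\nu_s').$$
Girsanov's theorem, with convexity of $H$ and Hölder's inequality respectively, gives

$$H(S_1\nu|S_1\nu')\le CW_2^2(\nu,\nu'), \tag{2.2}$$
$$|P_{t,t+1}f(z)|\le\big(P_{t,t+1}|f|^p(z')\big)^{1/p}e^{C|z-z'|^2/(p-1)},\qquad p>1. \tag{2.3}$$

None of these facts uses (S).

**Lemma 4.** Let $Y^1,\dots,Y^N$ be independent, with $\|Y^j-\mathbb EY^j\|_{\psi_2}\le\kappa$. Put $\bar m=\mathbb Em_Y$ and
$$\Delta^i=K(Y^i,m_Y)-K(Y^i,\bar m),\qquad R^i=\Delta^i-DK(Y^i,\bar m)[m_Y-\bar m].$$
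Then $\|\Delta^i\|_{\psi_2}\le C_\kappa N^{-1/2}$, and $\|R^i\|_{L^p}\le C_{\kappa,p}N^{-1}$ for every $p<\infty$.

*Proof.* We replace one particle at a time, as in [JT]. Put $\eta_j=(\delta_{Y^j}-\operatorname{Law}Y^j)/N$ and $m_j=\bar m+\eta_1+\dots+\eta_j$. The $m_j$ are probability measures, and $m_N=m_Y$. The $\eta_j$ are independent and centred, and $\|\eta_j\|$ has $\psi_2$-norm at most $C/N$.

Let $G$ be a real functional whose first two derivatives are bounded as in (R). Then
$$G(m_j)-G(m_{j-1})=DG(m_{j-1})[\eta_j]+r_j,\qquad |r_j|\le2L\min(\|\eta_j\|,\|\eta_j\|^2).$$
The first terms are martingale differences with conditional $\psi_2$-norm at most $C/N$. The upper bounds on $|r_j|$ are independent, with means at most $C/N^2$ and $\psi_2$-norms at most $C/N$. Therefore

$$\|G(m_j)-G(\bar m)\|_{\psi_2}\le CN^{-1/2}\qquad(j\le N). \tag{2.4}$$

Now let $G$ be a component of $K(z,\cdot)$. We have
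$$G(m_j)-G(\bar m)-DG(\bar m)[m_j-\bar m]=\sum_{l\le j}\big(DG(m_{l-1})-DG(\bar m)\big)[\eta_l]+\sum_{l\le j}r_l .$$
The last sum is $O(1/N)$ in $L^p$. The first sum is a martingale. Condition on $\eta_l$ and apply (2.4) to $m\mapsto DG(m)[\eta_l]/\|\eta_l\|$. This shows that each increment is $O(N^{-3/2})$ in $L^p$. By Burkholder's inequality, the martingale is $O(1/N)$ in $L^p$.

Finally, relabel so that $i=N$. Use these bounds with $j=N-1$ and $z=Y^N$, which is independent of $m_{N-1}$. Passing from $m_{N-1}$ to $m_N$ costs at most $2L\|\eta_N\|$. ∎

The hypotheses of Theorem 1 are in force in §§3–6.

## 3. Contraction with frozen coefficients

**Proposition 5.** There is $T_0$ such that the following hold uniformly in $t\ge0$.

(a) The measures $\mu_t$ and $\pi$ are uniformly subgaussian.

(b) The operator $P_{t,t+T_0}:L^2(\mu_{t+T_0})\to L^4(\mu_t)$ has norm $1$. On mean-zero functions it has norm at most $\frac12$.

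(c) $\int\chi^2(\delta_zP_{t,t+T_0}|\mu_{t+T_0})\,\mu_t(dz)\le C$.

*Proof.* **Drift towards the origin.** Let $\varphi_s$ be the flow of $\dot z=Az+JK(z,\pi)$. If $Z$ starts from $z$ and is frozen along $(\nu_s)$, Gronwall's lemma gives

$$\sup_{s\le T}|Z_s-\varphi_s(z)|\le C_T\Big(\sup_{s\le T}W_1(\nu_s,\pi)+\sup_{s\le T}|B_s|\Big). \tag{3.1}$$

Take $\nu_s=S_s\nu$ with $\nu=(1-\theta)\pi+\theta\delta_z$. Then $W_p^p(\nu,\pi)\le C\theta(1+|z|)^p$ for $p=1,2$. Also $S_T\nu\ge\theta\operatorname{Law}Z_T$, so (S) gives
$$\sqrt\theta\,\|Z_T\|_{L^2}\le C+Ce^{-\lambda T}\sqrt\theta\,(1+|z|).$$
By (S), $\pi$ is stationary. So (2.1) and (3.1) give
$$|\varphi_T(z)|\le(Ce^{-\lambda T}+C_T\theta)|z|+C_{T,\theta}.$$
Fix $T$ large and then $\theta$ small, so that $|\varphi_T(z)|\le|z|/2+C$.

Now apply (3.1) to the flow $(\mu_s)$ on consecutive intervals of length $T$. The frozen solution started from $z$ at time $t$ satisfies

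$$|Z_{t+s}|\le Ce^{-cs}|z|+\zeta,\qquad\|\zeta\|_{\psi_2}\le C. \tag{3.2}$$

Here $\zeta$ is a constant plus a geometrically weighted sum of Brownian oscillations. This proves (a) for $\mu_t$. Fatou's lemma gives it for $\pi$.

**Gain of integrability.** Below, each $L^p$ norm refers to $\mu_\cdot$ at the appropriate time. Average the $p$-th power of (2.3) over $z'$ in a fixed ball of $\mu_t$-mass at least $\frac12$. For $p\ge2$ this gives
$$|P_{t,t+1}f(z)|\le Ce^{C|z|^2/(p-1)}\|f\|_p.$$
Fix $p$ so large that $\mathbb Ee^{2C\zeta^2/(p-1)}\le2$. By (3.2),

$$|P_{t,t+s}f(z)|\le C\exp(Ce^{-cs}|z|^2)\,\|f\|_p\qquad(s\ge1). \tag{3.3}$$

For a large fixed $s$, the kernels $P_{t,t+s}$ are thus uniformly bounded from $L^p$ to $L^{2p}$. They are also contractions from $L^1$ to $L^1$. By Riesz–Thorin interpolation, for each $r\in[2,p]$ they are uniformly bounded from $L^r$ to $L^{r'}$, where $1/r'=1/r-1/(4p)$. A composition of finitely many of them therefore maps $L^2$ to $L^p$.

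Hence (3.3) holds with $\|f\|_2$ in place of $\|f\|_p$ for all large $s$. By (a), for all large $s$ we obtain the bound in (c) and a uniform bound from $L^2$ to $L^8$.

**Mixing.** This is Harris's argument [HM]. Choose $s\ge1$ such that $\mathbb E|Z_{t+s}|\le|z|/4+C$. By (2.3), if $|z|+|z'|\le R$, the laws $\delta_zP_{t,t+s}$ and $\delta_{z'}P_{t,t+s}$ share a mass of at least $c_R>0$. For $R$ large and then $\beta$ small, a maximal coupling therefore contracts the cost $1_{z\ne z'}(1+\beta|z|+\beta|z'|)$ by a fixed factor less than one. Iterating gives, for all $s$,
$$|P_{t,t+s}f(z)-\mu_{t+s}(f)|\le Ce^{-cs}(1+|z|)\|f\|_\infty .$$

So $P_{t,t+s}-\mu_{t+s}$ has norm at most $Ce^{-cs}$ from $L^\infty$ to $L^4$, and at most $2$ from $L^4$ to $L^4$. By interpolation, its norm from $L^8$ to $L^4$ tends to zero. Composing with the bound from $L^2$ to $L^8$ gives the second statement of (b) for large $T_0$.

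For the first statement, put $P=P_{t,t+T_0}$ and write $f=a+g$ with $g$ of mean zero. Then $Pg$ has mean zero, and
$$\|a+Pg\|_4^4\le a^4+8a^2\|Pg\|_4^2+3\|Pg\|_4^4\le(a^2+\|g\|_2^2)^2.\qquad∎$$

**Lemma 6.** (i) Let $M\ge1$, let $W$ be a Brownian motion and $w$ an adapted process, and suppose that
$$dZ^i=AZ^i\,dt+J\big((K(Z^i,\mu_t)+w^i)\,dt+dW^i\big),\qquad i\le M.$$
Put $\mathcal E(t)=H(\operatorname{Law}Z_t|\mu_t^{\otimes M})$. Then

$$\mathcal E(t+s)\le\mathcal E(t)+\tfrac12\mathbb E\!\int_t^{t+s}\!|w|^2,\qquad \mathcal E(t+T_0)\le\tfrac12\mathcal E(t)+\mathbb E\!\int_t^{t+T_0}\!|w|^2. \tag{3.4}$$

(ii) The measures $\pi$ and $\mu_t$, $t\ge T_0$, satisfy a uniform LSI. In particular, for all $M$ and $Q$,

$$W_2^2(Q,\mu_t^{\otimes M})\le CH(Q|\mu_t^{\otimes M})\qquad(t\ge T_0), \tag{3.5}$$

and the same holds with $\pi$ in place of $\mu_t$.

*Proof.* Let $P=P_{t,t+T_0}^{\otimes M}$. By Minkowski's inequality, the bound $\|P\|_{2\to4}=1$ tensorises. Consider any joint law $q_0(dz)q(z,dz')$ with second marginal $q_1$, and put
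$$\mathcal C=\int H\big(q(z,\cdot)\,|\,P(z,\cdot)\big)\,q_0(dz).$$
For bounded $\phi$, two uses of the entropy inequality give
$$q_1(\phi)\le2\mathcal C+2q_0(\log Pe^{\phi/2})\le2\mathcal C+\tfrac12H(q_0|\mu_t^{\otimes M})+\tfrac12\log\|Pe^{\phi/2}\|_4^4 .$$
The last term is at most $\log\mu_{t+T_0}^{\otimes M}(e^\phi)$. Taking the supremum over $\phi$ gives

$$H(q_1|\mu_{t+T_0}^{\otimes M})\le\tfrac12H(q_0|\mu_t^{\otimes M})+2\mathcal C. \tag{3.6}$$

For the law of $(Z_t,Z_{t+T_0})$ we have $\mathcal C\le\frac12\mathbb E\int_t^{t+T_0}|w|^2$. This proves the second inequality in (3.4). The first follows from the same bound on $\mathcal C$, over $[t,t+s]$, and the chain rule for entropy.

For (ii), take $M=1$ and the joint law $f(z')\mu_t(dz)P(z,dz')$, where $f$ is a bounded probability density with respect to $\mu_{t+T_0}$. The chain rule gives $\operatorname{Ent}f=H(q_0|\mu_t)+\mathcal C$. So (3.6) yields
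$$\operatorname{Ent}f\le3\mathcal C=3\int\operatorname{Ent}_{P(z,\cdot)}(f)\,\mu_t(dz)\le C\int\frac{|\nabla f|^2}f\,d\mu_{t+T_0}.$$
The last step is the LSI for the kernels from §2. Taking $\mu_0=\pi$ covers $\pi$. ∎

## 4. Contraction towards the moving solution

Assumption (S) compares solutions with $\pi$. We need to compare them with $\mu_t$.

**Proposition 7.** For every $\varepsilon>0$ there are $T$ and $t_*\ge T_0$ such that
$$W_1(S_T\nu,\mu_{t+T})\le\varepsilon W_2(\nu,\mu_t)\qquad\text{for all }t\ge t_*,\ \nu\in\mathcal P_2.$$

*Proof.* **Step 1: comparing increments.** Put $\|\eta\|_+=\|\eta\|+|\eta|(\mathbb R^n)$. Suppose that $\nu,\mu,\nu'$ lie within distance $r\le1$ of $\pi$ in this norm. We claim that

$$\|(S_T\nu-S_T\mu)-(S_T\nu'-\pi)\|\le C_T\big(\|(\nu-\mu)-(\nu'-\pi)\|+r\|\nu-\mu\|_++r\|\nu'-\pi\|_+\big). \tag{4.1}$$

Let $\mathbb E_z$ and $P_s$ refer to the equation frozen at $\pi$. Fix $s\le T$ and a $1$-Lipschitz function $f$. For a field $a=a_u(z)$, put $|a|_s^2=\int_0^s\|a_u\|_\infty^2du$ and
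$$G(a)(z)=\mathbb E_z\Big[e^{\int_0^sa_u(Z_u)\cdot dB_u-\frac12\int_0^s|a_u(Z_u)|^2du}\big(f(Z_s)-P_sf(z)\big)\Big].$$
We have $G(0)=0$ and $\operatorname{Var}_zf(Z_s)\le C_T$. Differentiate the exponential and apply Cauchy–Schwarz. On $|\cdot|_s$-bounded sets, this bounds the first two derivatives of $G$, uniformly in $z$, $f$ and $s$.

With $a^\nu_u=K(\cdot,S_u\nu)-K(\cdot,\pi)$, Girsanov's theorem gives $S_s\nu(f)=\nu(P_sf)+\nu(G(a^\nu))$. Put $\eta_s=S_s\nu-S_s\mu$. By (R) and (2.1), uniformly in space,
$$a^\nu,\,a^\mu=O_T(r),\qquad a^\nu_u-a^\mu_u=DK(\cdot,\pi)[\eta_u]+O_T(r\|\eta_0\|).$$
Consequently
$$\begin{aligned}\eta_s(f)&=\eta_0(P_sf)+\eta_0(G(a^\nu))+\mu\big(G(a^\nu)-G(a^\mu)\big)\\&=\eta_0(P_sf)+\pi\big(G'(0)\,DK(\cdot,\pi)[\eta_\cdot]\big)+O_T(r\|\eta_0\|_+).\end{aligned}$$
The middle term is linear in $\eta$ and bounded by $C_T(\int_0^s\|\eta_u\|^2du)^{1/2}$. Also $\operatorname{Lip}P_sf\le C_T$. Subtract the same identity for the pair $(\nu',\pi)$, take the supremum over $f$, square, and apply Gronwall's lemma. This proves (4.1).

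**Step 2: moving the perturbation from $\mu_t$ to $\pi$.** Put $\mu=\mu_t$ and $\sigma^2=H(\nu|\mu)$. By (2.2), at the cost of one extra unit of time, it suffices to prove $W_1(S_T\nu,S_T\mu)\le\varepsilon\sigma$.

Fix a small $\delta>0$. By (S), (2.2) and Pinsker's inequality, $W_2(\mu,\pi)+\|\mu-\pi\|_+\le\delta$ for all large $t$. If $\sigma\ge\delta$, then (S) and (3.5) give
$$W_1(S_T\nu,S_T\mu)\le C_0e^{-\lambda T}\big(W_2(\nu,\mu)+2\delta\big)\le Ce^{-\lambda T}\sigma.$$

Suppose now that $\sigma<\delta$. Write $\nu=(1+g)\mu$ and $E=\{|g|\le\frac14\}$. Then
$$\int_Eg^2d\mu+\int_{E^c}|g|\,d\mu\le C\sigma^2,\qquad\int(1+|z|^2)|g|\,d\mu\le C\sigma.$$
The first bound follows from $(1+g)\log(1+g)-g\ge c\min(g^2,|g|)$. The second follows from Proposition 5(a) and the weighted Pinsker inequality [BV],
$$\int\phi\,d|\nu-\mu|\le\big(\tfrac32+\log\mu(e^{2\phi})\big)\big(\sigma+\tfrac12\sigma^2\big),\qquad\phi\ge0.$$

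Define $\zeta=g1_E\,(\mu\wedge\pi)$ and $\nu'=\pi+\zeta-\zeta(1)\pi$. Then $\nu'$ is a probability measure, and $\chi^2(\nu'|\pi)\le\int_Eg^2d\mu\le C\sigma^2$. By (3.5) and Pinsker's inequality,
$$W_2(\nu',\pi)+\|\nu'-\pi\|_++\|\nu-\mu\|_+\le C\sigma.$$

Moreover, $(\nu-\mu)-(\nu'-\pi)=e-e(1)\pi$, where $e=g1_{E^c}\mu+g1_E(\mu-\pi)^+$. Cauchy–Schwarz and the fourth moment bound on $\mu$ give
$$\int(1+|z|)\,d|e|\le C\sigma^{3/2}+C\sigma\Big(\int(1+|z|^2)\,d(\mu-\pi)^+\Big)^{1/2}\le C\delta^{1/4}\sigma .$$
Apply (4.1) with $r=C\delta$, and apply (S) to $\nu'$. We obtain
$$W_1(S_T\nu,S_T\mu)\le(Ce^{-\lambda T}+C_T\delta^{1/4})\,\sigma.$$
Choose $T$ large and then $\delta$ small. ∎

## 5. Density bounds for the particle system

Consider the particle system with an adapted control $\alpha$ and any square-integrable initial condition:

$$dZ^i=AZ^i\,dt+J\big((K(Z^i,m_{Z_t})+\alpha^i)\,dt+dW^i\big). \tag{5.1}$$

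We do not assume exchangeability. The freezing error is $\Delta^i_t=K(Z^i_t,m_{Z_t})-K(Z^i_t,\mu_t)$. For $M\le N$, put
$$\mathcal D_M(t)=\sum_{i\le M}\mathbb E|\Delta_t^i|^2,\qquad\mathcal E_M(t)=H\big(\operatorname{Law}(Z_t^1,\dots,Z_t^M)\,|\,\mu_t^{\otimes M}\big).$$
Lemma 4 and the entropy inequality, applied to each $cN|\Delta^i_t|^2$, give

$$\mathcal D_M(t)\le C\frac MN\big(1+\mathcal E_N(t)\big). \tag{5.2}$$

The constant here may be large. The next lemma makes it small after a delay.

**Lemma 8.** For every $\varepsilon>0$ there are $T,t_*,C_\varepsilon$, independent of $N$, $\alpha$ and the initial condition, such that
$$\mathcal D_N(t+T)\le\varepsilon\,\mathcal E_N(t)+C_\varepsilon\Big(1+\mathbb E\int_t^{t+T}|\alpha|^2\Big)\qquad(t\ge t_*).$$

*Proof.* **Step 1: independent samples.** Let $Y\sim\mu_t^{\otimes N}$. We first show that

$$\mathbb E\,W_2^2(S_{T_0}m_Y,\mu_{t+T_0})\le C/N. \tag{5.3}$$

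Put $\beta_s=m_YP_{t,t+s}$. The density of $\beta_{T_0}$ with respect to $\mu_{t+T_0}$ is an average of $N$ i.i.d. random functions with mean $1$. So Proposition 5(c) gives $\mathbb E\chi^2(\beta_{T_0}|\mu_{t+T_0})\le C/N$. By (3.5) and $H\le\chi^2$, also $\mathbb EW_2^2(\beta_{T_0},\mu_{t+T_0})\le C/N$.

Run independent particles with kernels $P_{t,t+s}$ from the points $Y^i$. Lemma 4 applies to them unconditionally, with $\bar m=\mu_{t+s}$. It also applies conditionally on $Y$, with $\bar m=\beta_s$. Subtracting and averaging over $i$ gives
$$\mathbb E\int|K(z,\beta_s)-K(z,\mu_{t+s})|^2\,\beta_s(dz)\le C/N\qquad(s\le T_0).$$
Couple synchronously the nonlinear process and the process with kernels $P_{t,t+s}$, both started from $m_Y$. Gronwall's lemma gives $\mathbb EW_2^2(S_{T_0}m_Y,\beta_{T_0})\le C/N$. This proves (5.3).

**Step 2: contraction.** For $t\ge T_0$, couple $Z_t$ optimally with $Y$. By (2.1), (3.5) and (5.3),
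$$N\,\mathbb EW_2^2(S_{T_0}m_{Z_t},\mu_{t+T_0})\le C\big(1+\mathcal E_N(t)\big).$$
Apply Proposition 7 to $S_{T_0}m_{Z_t}$. For any $\varepsilon'>0$ we obtain $T$ and $t_*$ such that

$$N\,\mathbb EW_1^2(S_Tm_{Z_t},\mu_{t+T})\le\varepsilon'\big(1+\mathcal E_N(t)\big)\qquad(t\ge t_*). \tag{5.4}$$

**Step 3: Sznitman's coupling [S].** Put $\nu_s=S_{s-t}m_{Z_t}$ for $s\ge t$. Let $\bar Z^i$ be frozen along $(\nu_s)$, driven by $W^i$, and started from $Z^i_t$ at time $t$. Conditionally on the past at time $t$, the $\bar Z^i_s$ are independent with average law $\nu_s$. Lemma 4 gives
$$\sum_i\mathbb E|K(\bar Z_s^i,m_{\bar Z_s})-K(\bar Z^i_s,\nu_s)|^2\le C_T\qquad(t\le s\le t+T).$$
Gronwall's lemma then gives
$$\sum_i\mathbb E|Z^i_{t+T}-\bar Z^i_{t+T}|^2\le C_T\Big(1+\mathbb E\int_t^{t+T}|\alpha|^2\Big).$$
By these two bounds and (R), the sum $\sum_i\mathbb E|K(Z^i_{t+T},m_{Z_{t+T}})-K(Z^i_{t+T},\nu_{t+T})|^2$ satisfies an estimate of the same form. Hence
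$$\mathcal D_N(t+T)\le2L^2N\,\mathbb EW_1^2(\nu_{t+T},\mu_{t+T})+C_T\Big(1+\mathbb E\int_t^{t+T}|\alpha|^2\Big).$$
Now use (5.4). ∎

**Proposition 9.** The densities $h_M=d\rho^M_t/d\mu_t^{\otimes M}$ exist. There are $q>1$ and $c_0>0$ such that, for all $t$ and $N$,
$$\|h_N\|_{L^q(\mu_t^{\otimes N})}\le C,\qquad\|h_M\|_{L^3(\mu_t^{\otimes M})}\le C\quad\text{for }M\le c_0N.$$

*Proof.* Fix $\tau\ge0$ and $M\le N$. Let $Q$ be a probability measure with a bounded density $\psi$ with respect to $\rho^M_\tau$, and put $\mathcal H=H(Q|\rho_\tau^M)$. Tilt the law of (1.1) by $\psi(Z^1_\tau,\dots,Z^M_\tau)$. By the Girsanov–Föllmer representation [Le], under the tilted law the particles solve (5.1) on $[0,\tau]$, with
$$\mathcal E_N(0)+\tfrac12\mathbb E\int_0^\tau|\alpha|^2=\mathcal H.$$
Since $\psi$ is bounded, $\mathcal D_N$ is bounded on $[0,\tau]$.

Apply (3.4) with $w=\alpha+\Delta$, so that $|w|^2\le\frac54|\alpha|^2+5|\Delta|^2$. Average its two inequalities with weights $\frac9{10}$ and $\frac1{10}$. This gives the one-step recursion
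$$\mathcal E_M(t+T_0)\le\tfrac{19}{20}\mathcal E_M(t)+\tfrac{11}{16}\mathbb E\int_t^{t+T_0}|\alpha|^2+\tfrac{11}4\int_t^{t+T_0}\mathcal D_M .$$
Iterate it backwards, and use the first inequality of (3.4) on the remaining initial interval. We obtain

$$\mathcal E_M(t)\le\tfrac{11}8\mathcal H+C_1\sup_{s\le t}\mathcal D_M(s)\qquad(t\le\tau). \tag{5.5}$$

The same bound holds with $N$ in place of $M$. In particular, $\mathcal E_N$ is bounded on $[0,\tau]$.

Take $\varepsilon=1/(2C_1)$ in Lemma 8. By (3.4) and (5.2),
$$\mathcal E_N(t)\le2\mathcal H+C\int_0^t(1+\mathcal E_N).$$
So Gronwall's lemma and (5.2) give $\mathcal D_N\le C(1+\mathcal H)$ up to time $\min(\tau,t_*+T)$. At later times Lemma 8 applies. Hence
$$\sup_{[0,\tau]}\mathcal D_N\le\varepsilon\sup_{[0,\tau]}\mathcal E_N+C(1+\mathcal H).$$
Together with (5.5) for $N$ particles, this gives $\sup_{[0,\tau]}\mathcal E_N\le C(1+\mathcal H)$. Insert this into (5.2) and (5.5):

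$$H(Q|\mu_\tau^{\otimes M})\le\Big(\frac{11}8+C\frac MN\Big)H(Q|\rho^M_\tau)+C. \tag{5.6}$$

Taking $Q=\rho_\tau^M$ shows that $h_M$ exists. Let $q>1$ be such that the factor in (5.6) is at most $q/(q-1)$. Take $\psi$ proportional to $h_M^{q-1}1_{\{1/j\le h_M\le j\}}$. Since $H(Q|\mu_\tau^{\otimes M})=H(Q|\rho^M_\tau)+Q(\log h_M)$, inequality (5.6) becomes
$$\log\int h_M^q\,1_{\{1/j\le h_M\le j\}}\,d\mu_\tau^{\otimes M}\le(q-1)C.$$
Let $j\to\infty$. Some fixed $q>1$ is admissible for $M=N$. The value $q=3$ is admissible as soon as $CM/N\le\frac18$. ∎

## 6. Proof of Theorem 1

By (5.6), $H(\rho^k_t|\mu_t^{\otimes k})\le C$ for all $k$. This proves the entropy bound for $k>c_0N/2$. Since $H\le\chi^2$, it remains to bound $\chi^2$ for $1\le k\le c_0N/2$. Put $M=\lfloor c_0N\rfloor$, so that $M\ge\max(2,k,c_0N/2)$.

**Step 1: reduction to one particle.** We use the Hoeffding decomposition; see [BDJ, KJ] for its use in mean-field limits. In $L^2(\mu_t^{\otimes M})$,
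$$h_M=\sum_{S\subset\{1,\dots,M\}}g_{|S|}(z^S),$$
where $g_0=1$ and each $g_j$, $j\ge1$, is symmetric and has mean zero in each variable. The summands are orthogonal, and $h_k$ is the partial sum over $S\subset\{1,\dots,k\}$. By Proposition 9, $\sum_j\binom Mj\|g_j\|_2^2\le C$. Since $\binom kj\le(k/M)^j\binom Mj$, we get

$$\chi^2(\rho^k_t|\mu_t^{\otimes k})\le k\|g_1\|_2^2+C\frac{k^2}{N^2},\qquad\|g_1\|_2^2\le\frac CN,\qquad\|g_2\|_2\le\frac CN. \tag{6.1}$$

Put $x(t)=\|g_1\|_2$ and $\omega(t)=W_1(\rho^1_t,\mu_t)$. By Cauchy–Schwarz, $\omega\le Cx$. It suffices to prove $\sup_tx(t)\le C/N$.

**Step 2: the conditional drift.** Define
$$a_t(z)=\mathbb E[\Delta^1_t\mid Z^1_t=z],\qquad\ell_t(z)=DK(z,\mu_t)[\rho^1_t-\mu_t].$$
Then $|\ell_t|\le L\omega(t)$. We claim that

$$\|h_1a_t-\ell_t\|_{L^2(\mu_t)}\le C/N. \tag{6.2}$$

Let $\phi(z,y)=DK(z,\mu_t)[\delta_y-\mu_t]$. It has $\mu_t$-mean zero in $y$, and $|\phi(z,y)|\le C(1+|y|)$. Write
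$$\Delta_t^1=\frac1N\sum_{j\ge2}\phi(Z_t^1,Z_t^j)+R.$$
The remainder $R$ is the term $R^1$ of Lemma 4 plus $\phi(Z_t^1,Z_t^1)/N$. So it is $O(1/N)$ in every $L^p(\mu_t^{\otimes N})$. By Hölder's inequality and the bound on $h_N$, it is $O(1/N)$ in $L^4(\rho^N_t)$. Therefore
$$\big\|h_1\,\mathbb E[R\mid Z_t^1=\cdot\,]\big\|^2_{L^2(\mu_t)}\le\mathbb E\big[h_1(Z^1_t)|R|^2\big]\le\|h_1\|_3^{3/2}\|R\|^2_{L^4(\rho^N_t)}\le C/N^2.$$
The sum over $j$ contributes to $h_1a_t$ the function
$$\frac{N-1}N\int\phi(z,y)h_2(z,y)\,\mu_t(dy)=\frac{N-1}N\Big(\ell_t(z)+\int\phi(z,y)g_2(z,y)\,\mu_t(dy)\Big).$$
Now (6.1) gives (6.2).

**Step 3: two estimates.** Let $f$ be smooth with bounded derivatives. For the equation frozen along a flow $(\nu_s)$, let $u_s(z)$ be the expectation of $f$ at time $t'$, starting from $z$ at time $s$. Itô's formula for $u_s(Z^1_s)$ gives

$$\rho^1_{t'}(f)=\rho^1_t(u_t)+\int_t^{t'}\rho_s^1\Big[\big(a_s+K(\cdot,\mu_s)-K(\cdot,\nu_s)\big)\cdot J^{\mathsf T}\nabla u_s\Big]ds. \tag{6.3}$$

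If $K$ is only Lipschitz in $z$, define $u$ with a mollified force. The forces converge uniformly and $\nabla u$ stays bounded, so the resulting errors vanish in the estimates below.

*First take $\nu_s=\mu_s$.* Then $\mu_{t'}(f)=\mu_t(u_t)$. Itô's isometry gives
$$\int_t^{t'}\mu_s\big(|J^{\mathsf T}\nabla u_s|^2\big)ds\le\operatorname{Var}_{\mu_{t'}}f.$$
By (6.2), (6.3) and duality,
$$x(t')\le\vartheta\,x(t)+C\big(\sup\omega+1/N\big)\qquad(0\le t'-t\le T_0).$$
Here $\vartheta=1$ in general, and $\vartheta=\frac12$ when $t'-t=T_0$, by Proposition 5(b). Since $x(0)=0$,

$$\sup x\le C_2\big(\sup\omega+1/N\big). \tag{6.4}$$

*Next take $\nu_s=S_{s-t}\rho^1_t$ and $\operatorname{Lip}f\le1$.* By (R), $K(\cdot,\rho^1_s)-K(\cdot,\mu_s)=\ell_s+O(\omega(s)^2)$. So (6.1) and (6.2) give
$$\rho^1_s\big(|a_s+K(\cdot,\mu_s)-K(\cdot,\rho^1_s)|\big)\le\|h_1a_s-\ell_s\|_1+\|g_1\ell_s\|_1+C\omega(s)^2\le C/N.$$
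Also $|K(\cdot,\rho^1_s)-K(\cdot,\nu_s)|\le LW_1(\rho^1_s,\nu_s)$. Formula (6.3) and Gronwall's lemma yield

$$W_1(\rho^1_{t+s},S_s\rho^1_t)\le C_T/N\qquad(t\ge0,\ s\le T). \tag{6.5}$$

**Step 4: conclusion.** Take $T$ and $t_*$ from Proposition 7. Inequality (6.5) with $t=0$ gives $\omega\le C_\varepsilon/N$ on $[0,t_*+T]$. For $t\ge t_*$, Proposition 7, (6.5) and (3.5) give
$$\omega(t+T)\le\varepsilon W_2(\rho^1_t,\mu_t)+C_\varepsilon/N\le C\varepsilon\,x(t)+C_\varepsilon/N.$$
Choose $\varepsilon$ with $CC_2\varepsilon\le\frac12$. Since $\sup x$ is finite by (6.1), inequality (6.4) gives $\sup x\le C/N$. ∎

## 7. Proof of Theorem 2

We verify (S). The first step is the distorted-entropy computation of [HTW, §3.2], with Hérau's time weights [H].

**Lemma 10.** Let $\Phi:\mathbb R^D\to\mathbb R$ have a $\Lambda$-Lipschitz gradient and grow at least quadratically. Let $p_t$ be the law of the kinetic or overdamped Langevin process with potential $\Phi$, and let $\pi_\Phi$ be its Gibbs measure. Then
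$$H(p_1|\pi_\Phi)+c\,I(p_1|\pi_\Phi)\le H(p_0|\pi_\Phi),$$
where $c>0$ depends only on $\Lambda$ and $\gamma$.

*Proof.* Suppose first that $\Phi$ is smooth, with bounded derivatives of every order at least two. Suppose also that $g_0=dp_0/d\pi_\Phi$ is smooth, positive, and constant outside a compact set. Then $g_t=dp_t/d\pi_\Phi$ is bounded above and below and has bounded derivatives on $[0,1]$. This justifies the calculations.

In the kinetic case $\partial_tg=\mathcal Lg$, where
$$\mathcal L=-v\cdot\nabla_x+\nabla\Phi\cdot\nabla_v+\gamma(\Delta_v-v\cdot\nabla_v),\qquad[\nabla,\mathcal L]=(\nabla^2\Phi\,\nabla_v,\ -\nabla_x-\gamma\nabla_v).$$
Put $u=\log g$. Let $a$ and $b$ be the $L^2(p_t)$-norms of $\nabla_xu$ and $\nabla_vu$. Consider the distorted entropy
$$\Gamma H(p_t|\pi_\Phi)+\int\langle\nabla u,\Sigma_t\nabla u\rangle\,dp_t,\qquad\Sigma_t=\begin{pmatrix}t^3&2t^2\\2t^2&5t\end{pmatrix}\otimes\mathrm{Id}\succeq0.$$
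The function $(g,\nabla g)\mapsto\langle\nabla g,\Sigma_t\nabla g\rangle/g$ is convex, so the second-order terms in the time derivative are nonpositive. For $t\le1$, the derivative of the integral is therefore at most
$$\int\Big(\langle\nabla u,\dot\Sigma_t\nabla u\rangle+2\langle\Sigma_t\nabla u,[\nabla,\mathcal L]u\rangle\Big)dp_t\le-t^2a^2+(18+2\Lambda+4\gamma)\,tab+(5+4\Lambda)b^2 .$$
Also $\frac d{dt}H(p_t|\pi_\Phi)=-\gamma b^2$. So the distorted entropy is nonincreasing if $\gamma\Gamma=(9+\Lambda+2\gamma)^2+5+4\Lambda$. Since $\Sigma_0=0$ and $\Sigma_1\succeq\frac16\mathrm{Id}$, the claim follows.

In the overdamped case, $\dot H=-I$ and $\dot I\le2\Lambda I$. So $(1+2\Lambda)H+tI$ is nonincreasing on $[0,1]$.

The general case follows by approximating $g_0$ in entropy, mollifying $\Phi$, and using lower semicontinuity of $H$ and $I$. ∎

We now treat (1.4). For (1.3), omit the velocities. Let $\mathcal N$ be the standard Gaussian law and $\nu^x$ the position marginal of $\nu$. Define $\bar\pi=\pi\otimes\mathcal N$, which is stationary, and
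$$\bar{\mathcal F}(\nu)=\mathcal F(\nu^x)-\mathcal F(\pi)+H(\nu|\nu^x\otimes\mathcal N),\qquad\bar{\mathcal I}(\nu)=\int\big|\nabla\log\nu+(\nabla U_{\nu^x}(x),v)\big|^2d\nu.$$
Apply Jensen's inequality to the position part of $\bar{\mathcal I}$. Apply the Gaussian log-Sobolev and Talagrand inequalities conditionally on $x$. Then (PL) gives

$$cW_2^2(\nu,\bar\pi)\le\bar{\mathcal F}(\nu)\le C\bar{\mathcal I}(\nu). \tag{7.1}$$

As in [GM], we pass to the nonlinear flow through the particle system. Let $\Phi(x)=NF(m_x)$. Then $\nabla_i\Phi=\nabla U_{m_x}(x^i)$, so $\nabla\Phi$ is $2L$-Lipschitz. Writing $s(m)^2=\int|x|^2dm$, (R) gives

$$|F(m)-F(m')|\le C\big(1+s(m)+s(m')\big)W_2(m,m'). \tag{7.2}$$

Apply the left inequality of (PL) to $m*\mathcal N$, whose density is at most $1$, and use (7.2). This gives $F(m)\ge c\,s(m)^2-C$. So Lemma 10 applies to $\Phi$, with a constant independent of $N$.

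Take $p_0=\nu^{\otimes N}$ with $\bar{\mathcal F}(\nu)<\infty$. Up to a constant that cancels,
$$\frac1NH(p_t|\pi_\Phi)=\mathbb EF(m_{X_t})+\frac12\mathbb E|V_t^1|^2+\frac1N\int p_t\log p_t.$$
Finite-time propagation of chaos [S] gives $\mathbb EW_2^2(m_{Z_t},S_t\nu)\to0$. So the first two terms converge, by (7.2). The third term is at least the corresponding integral for one particle, with equality at $t=0$. That integral is lower semicontinuous in $W_2$.

For the Fisher information, every smooth compactly supported vector field $\xi$ satisfies
$$\frac1NI(p_1|\pi_\Phi)\ge\mathbb E\Big[2\xi(Z_1^1)\cdot\big(\nabla U_{m_{X_1}}(X_1^1),V^1_1\big)-2\operatorname{div}\xi(Z_1^1)-|\xi(Z_1^1)|^2\Big].$$
Let $N\to\infty$ in Lemma 10, and then take the supremum over $\xi$. We get
$$\bar{\mathcal F}(S_1\nu)+c\,\bar{\mathcal I}(S_1\nu)\le\bar{\mathcal F}(\nu).$$
By (7.1), $\bar{\mathcal F}(S_j\nu)$ decays geometrically in $j$.

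Finally, $U_m-U_\pi$ is $LW_1(m,\pi)$-Lipschitz. Hence
$$\bar{\mathcal F}(\nu)=H(\nu|\bar\pi)+F(\nu^x)-F(\pi)-\int U_\pi\,d(\nu^x-\pi)\le H(\nu|\bar\pi)+\tfrac L2W_1^2(\nu,\bar\pi).$$
By (2.1) and (2.2), $\bar{\mathcal F}(S_1\nu)\le CW_2^2(\nu,\bar\pi)$ for every $\nu\in\mathcal P_2$. With the geometric decay and (7.1), this proves (S) at integer times. Inequality (2.1) extends it to all times. ∎

## 8. Proof of Theorem 3

By §7, the dynamics (1.3) satisfies (S). Take $\mu_t\equiv\pi$. By Lemma 6, $\Pi=\pi^{\otimes N}$ satisfies log-Sobolev, Poincaré and Talagrand inequalities uniformly in $N$.

Write $\pi_N=\mathcal Z^{-1}e^{-\Psi}\Pi$ with $\Pi(\Psi)=0$. Then $\nabla_i\Psi=\nabla U_{m_x}(x^i)-\nabla U_\pi(x^i)$, so $\nabla\Psi$ is $3L$-Lipschitz. Lemma 4 and Poincaré's inequality give $\Pi(|\nabla\Psi|^2+\Psi^2)\le C$. Taylor expansion along an optimal coupling then gives, for every $Q$,

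$$Q(|\Psi|)\le C\big(1+W_2^2(Q,\Pi)\big)\le C\big(1+H(Q|\Pi)\big). \tag{8.1}$$

**A defective LSI.** Let $Q=f^2\pi_N$ be a probability measure, with $f$ smooth, positive, and constant outside a compact set. Adding the drift $\nabla\log f^2$ to the particle system makes $Q$ stationary. Lemma 8, applied to this stationary controlled process, gives
$$Q(|\nabla\Psi|^2)\le2\varepsilon H(Q|\Pi)+C_\varepsilon\big(1+I(Q|\pi_N)\big).$$
The LSI for $\Pi$ gives $H(Q|\Pi)\le C\big(I(Q|\pi_N)+Q(|\nabla\Psi|^2)\big)<\infty$. Taking $\varepsilon$ small, we get
$$H(Q|\Pi)\le C\big(1+I(Q|\pi_N)\big).$$
In particular $H(\pi_N|\Pi)\le C$. By (8.1), $\log\mathcal Z=-H(\pi_N|\Pi)-\pi_N(\Psi)\le C$. Hence

$$H(Q|\pi_N)=H(Q|\Pi)+Q(\Psi)+\log\mathcal Z\le C\big(1+I(Q|\pi_N)\big). \tag{8.2}$$

By density, this extends to all normalised $f\in H^1(\pi_N)$.

**Tightening.** By Rothaus's lemma [BGL, §5.1], (8.2) and a uniform Poincaré inequality imply a uniform LSI. Suppose that no uniform Poincaré inequality holds. Then there are $N_j$ and functions $f_j$ of mean $0$ and variance $1$ under $\pi_{N_j}$, with $\pi_{N_j}(|\nabla f_j|^2)\to0$.

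By (8.2), the $f_j^2$ are uniformly integrable. Truncating at a fixed level $B$, we may assume that $|f_j|\le B$ and $\operatorname{Var}_{\pi_{N_j}}f_j\ge\frac12$.

Let $\theta:\mathbb R\to[0,1]$ be a smooth cutoff, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. Apply Poincaré's inequality for $\Pi=\pi^{\otimes N_j}$ to $f_j\,\theta(\Psi/R)$. Since $\Pi(|\Psi|>R)\le C/R^2$, this gives
$$\operatorname{Var}_\Pi f_j\le Ce^{2R}\,\pi_{N_j}(|\nabla f_j|^2)+CB^2/R^2.$$
Let $j\to\infty$ and then $R\to\infty$. Thus $f_j-\Pi(f_j)\to0$ in $\Pi$-probability. Since $H(\pi_{N_j}|\Pi)\le C$, the same holds in $\pi_{N_j}$-probability. The $f_j$ are uniformly bounded, so $\operatorname{Var}_{\pi_{N_j}}f_j\to0$. This is a contradiction. ∎

## References

[AGS] L. Ambrosio, N. Gigli, G. Savaré, *Gradient Flows in Metric Spaces and in the Space of Probability Measures*, Birkhäuser, 2008.

[AL] M. Arnese, D. Lacker, Sharp propagation of chaos for mean field Langevin dynamics, control, and games, arXiv:2603.10988.

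[BD] A. Bernou, M. Duerinckx, Uniform-in-time estimates on the size of chaos for interacting Brownian particles, arXiv preprint, 2024.

[BDJ] D. Bresch, M. Duerinckx, P.-E. Jabin, A duality method for mean-field limits with singular interactions, arXiv preprint, 2024.

[BGL] D. Bakry, I. Gentil, M. Ledoux, *Analysis and Geometry of Markov Diffusion Operators*, Springer, 2014.

[BV] F. Bolley, C. Villani, Weighted Csiszár–Kullback–Pinsker inequalities and applications to transportation inequalities, Ann. Fac. Sci. Toulouse 14 (2005).

[CLRW] F. Chen, Y. Lin, Z. Ren, S. Wang, Uniform-in-time propagation of chaos for kinetic mean field Langevin dynamics, arXiv:2307.02168.

[CRW] F. Chen, Z. Ren, S. Wang, Uniform-in-time propagation of chaos for mean field Langevin dynamics, arXiv:2212.03050.

[DGPS] M. Delgadino, R. Gvalani, G. Pavliotis, S. Smith, Phase transitions, logarithmic Sobolev inequalities, and uniform-in-time propagation of chaos for weakly interacting diffusions, arXiv:2112.06304.

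[DT] F. Delarue, A. Tse, Uniform in time weak propagation of chaos on the torus, arXiv preprint, 2021.

[G] N. Gozlan, A characterization of dimension free concentration in terms of transportation inequalities, Ann. Probab. 37 (2009).

[GM] A. Guillin, P. Monmarché, Uniform long-time and propagation of chaos estimates for mean field kinetic particles in non-convex landscapes, J. Stat. Phys. 185 (2021).

[H] F. Hérau, Short and long time behavior of the Fokker–Planck equation in a confining potential and applications, J. Funct. Anal. 244 (2007).

[HM] M. Hairer, J. Mattingly, Yet another look at Harris' ergodic theorem for Markov chains, Progr. Probab. 63 (2011).

[HR] E. Hess-Childs, K. Rowan, Higher-order propagation of chaos in $L^2$ for interacting diffusions, arXiv:2310.09654.

[HTW] X. He, X. Tan, R. Wu, Convergence of simulated annealing using kinetic Langevin dynamics, arXiv:2206.06179.

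[JT] B. Jourdain, A. Tse, Central limit theorem over non-linear functionals of empirical measures with applications to the mean-field fluctuation of interacting diffusions, Electron. J. Probab. 26 (2021).

[KJ] N. Khoury, P.-E. Jabin, Quantitative estimates for mean-field limits and correlation functions through a duality framework, arXiv:2605.02058.

[L] D. Lacker, Hierarchies, entropy, and quantitative propagation of chaos for mean field diffusions, Probab. Math. Phys. 4 (2023).

[Le] C. Léonard, Girsanov theory under a finite entropy condition, Séminaire de Probabilités XLIV (2012).

[LL] D. Lacker, L. Le Flem, Sharp uniform-in-time propagation of chaos, arXiv:2205.12047.

[M] P. Monmarché, Equivalence between $N$-particle log-Sobolev inequalities and non-linear Łojasiewicz inequalities for a class of mean field systems, arXiv:2609.06574.

[MRW] P. Monmarché, Z. Ren, S. Wang, Time-uniform log-Sobolev inequalities and applications to propagation of chaos, arXiv:2401.07966.

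[RW] Z. Ren, S. Wang, Size of chaos for Gibbs measures of mean field interacting diffusions, arXiv preprint, 2024.

[S] A.-S. Sznitman, Topics in propagation of chaos, Lecture Notes in Math. 1464, Springer, 1991.

[V] C. Villani, *Hypocoercivity*, Mem. Amer. Math. Soc. 202 (2009).

[W] F.-Y. Wang, Hypercontractivity and applications for stochastic Hamiltonian systems, J. Funct. Anal. 272 (2017).

[Z] M. S. Zhang, Sharp propagation of chaos in Rényi divergence, arXiv:2601.10076.
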